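\documentclass{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Treg}{\mathcal{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\cyc}{cyc}
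\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
Bonnaf\'e and Rouquier have used the rational Cherednik algebra to attach to a complex reflection group a set of Calogero-Moser cellular characters, which play the role of the left cell representations of a Weyl group. We determine these characters for the groups $G(r,1,n)$ and all parameters. They record the multiplicities in the joint spectrum of the Gaudin elements, a commuting family which degenerates to the Dunkl-Opdam subalgebra. We show that for any finite dimensional module over the graded Hecke algebra of type $A$, these multiplicities are the coefficients of the class of the module in the Mirkovi\'c-Vilonen basis. Lacabanne conjectured that the cellular characters are given by Lusztig's canonical basis. We deduce that this is true up to a unitriangular matrix with non-negative entries, and that it is false for $G(4,1,16)$. As a second application we prove the conjecture of Anderson and Kogan that the Mirkovi\'c-Vilonen basis of type $A$ contains every cluster monomial.
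\end{abstract}

\title{Calogero-Moser cells and Mirkovi\'c-Vilonen cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction.}

No Kazhdan-Lusztig basis is known for a general complex reflection group $W$. Nevertheless, Bonnaf\'e and Rouquier \cite{BoRo} have defined left cells and cellular characters for $W$ by means of the center of the rational Cherednik algebra at $\kappa=0$. To compute the cellular characters one must find the dimensions of the generalized eigenspaces of certain commuting elements of $\CC W$, the Gaudin elements, on each irreducible $W$-module.

For $W=G(r,1,n)$, Lacabanne \cite{Lac} conjectured that the cellular characters are the constructible characters which Leclerc and Miyachi \cite{LeMi} obtained from a canonical basis. He proved this for $n=2$ and for generic parameters; see \cite{JaLa} for recent work on the conjecture. Our first main result, Theorem~\ref{spectrum theorem}, computes the joint spectrum of the Gaudin elements, with multiplicities, in terms of Mirkovi\'c-Vilonen (MV) cycles. It gives the cellular characters of $G(r,1,n)$ for all parameters (Theorem~\ref{cell theorem}). The conjecture turns out to be false, and becomes true when the canonical basis is replaced by the MV basis. Our second main result, Theorem~\ref{cluster theorem}, is that in type $A$ all cluster monomials belong to the MV basis. This was conjectured by Anderson and Kogan \cite{AnKo} (see also \cite{Kam}), and was proved for certain clusters attached to reduced words in \cite{BGL}.

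One step of our argument parallels the method of Griffeth \cite{Gri}. He showed that the commutative subalgebra of Dunkl and Opdam \cite{DuOp} acts triangularly on the standard modules, with eigenvalues read off from standard tableaux, so that for generic parameters an eigenvector is determined by its leading term. At $\kappa=0$ we regard this subalgebra as a limit of the Gaudin elements. For multipartitions made of rows and generic parameters, a Gaudin eigenvalue is determined by its leading term, which is the content vector of a tableau. This lets us match the eigenvalues with points of an affine Grassmannian without constructing any eigenvectors. Specializing the parameters then becomes the fusion of MV cycles.

Apart from known facts about the two bases, the argument needs little more than linear algebra and Wronskians, and it applies when the spectrum is not simple. It has three limitations. It computes the cellular characters but does not describe the cells as subsets of $W$. It gives only partial information for $G(r,p,n)$ when $p$ and $n$ have a common factor. Finally, it says nothing about MV bases outside type $A$.

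Several ingredients have appeared elsewhere. The passage from Calogero-Moser matrices to spaces of functions is due to Wilson \cite{Wil}, and the description of Gaudin spectra by Wronski maps to Mukhin, Tarasov and Varchenko \cite{MTV}, \cite{MuVa}. For the symmetric group these ideas were applied to standard modules in \cite{Bel} and to cells in \cite{BGW}. The degeneration of Gaudin elements to Jucys-Murphy elements is used in \cite{Lac}. The realization of Cherednik algebras as Coulomb branches (see \cite{Web}) suggests that MV cycles should appear, though we do not use it. Our counterexample comes from the imaginary vector of Leclerc \cite{Lec}. Dranowski, Kamnitzer and Morton-Ferguson used the same example, in the appendix to \cite{BKK}, to distinguish the MV basis from other perfect bases by computer; we check what we need by hand.

Here are the statements. Let $U$ be the group of upper unitriangular $N$ by $N$ matrices and let $\BB$ be the MV basis of $\CC[U]$. Let $\HH_n$ be the graded Hecke algebra of $S_n$. Its Gaudin elements $H_1(z),\dots,H_n(z)$ depend on a point $z \in (\CC^\times)^n$ with distinct coordinates. A finite dimensional $\HH_n$-module $M$ with weights in $\{1,\dots,N-1\}^n$ has a class $[M] \in \CC[U]$, and we write $[M]=\sum_{b \in \BB} m_b(M) b$. The following is a simplified form of Theorem~\ref{spectrum theorem}.

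\begin{theorem} \label{intro spectrum}
For generic $z$ there are pairwise disjoint non-empty finite sets $\Sigma_b(z) \subseteq \CC^n$, indexed by the $b \in \BB$ of degree $n$, with the following property. For every $M$ as above, the joint generalized eigenspace of the $H_i(z)$ on $M$ for an eigenvalue $h \in \Sigma_b(z)$ has dimension $m_b(M)$, and there are no other eigenvalues.
\end{theorem}

Apart from a trivial case, the parameters for $G(r,1,n)$ amount to a sequence $a=(a_0,\dots,a_{r-1})$ of complex numbers up to a common shift. The essential case is that of integers, and we may then assume $n \leq a_j \leq N-n$. An $r$-partition $\lambda$ of $n$ determines an irreducible character $\chi^\lambda$ and a product of flag minors $\Delta_\lambda=\prod_j \Delta_{\lambda^j,a_j} \in \CC[U]$.

\begin{theorem} \label{intro cells}
Suppose the $a_j$ are integers with $n \leq a_j \leq N-n$.
\begin{enumerate}[(a)]
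\item The cellular characters of $G(r,1,n)$ are the non-zero characters among
\begin{equation*}
\gamma_b=\sum_\lambda (\text{coefficient of $b$ in $\Delta_\lambda$}) \, \chi^\lambda \quad \text{for $b \in \BB$.}
\end{equation*}
\item They are obtained from the constructible characters by a unitriangular matrix of non-negative integers.
\item If $r \geq 4$, $n=16$, and four of the $a_j$ are $s,s,s+2,s+2$ for some $s$, then the set of cellular characters differs from the set of constructible characters.
\end{enumerate}
\end{theorem}

\begin{theorem} \label{intro cluster}
Every cluster monomial of $\CC[U]$ belongs to $\BB$.
\end{theorem}

Section~\ref{notation} contains the definitions, and Section~\ref{bases section} collects the known results we use about the two bases. In Section~\ref{Gaudin section} we pass from $G(r,1,n)$ to $\HH_n$ and find equations for the Gaudin eigenvalues. In Section~\ref{lattice section} we produce solutions of these equations from lattices. Section~\ref{spectrum section} compares the two and proves Theorem~\ref{intro spectrum} and parts (a) and (b) of Theorem~\ref{intro cells}. Cluster monomials are treated in Section~\ref{cluster section}, the counterexample in Section~\ref{example section}, and $G(r,p,n)$ in Section~\ref{descent section}.

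\section{Notation and preliminaries} \label{notation}

Let $W=G(r,1,n)$ be the group of $n$ by $n$ monomial matrices whose non-zero entries are powers of $\zeta=e^{2\pi i/r}$. Write $s_{ik}$ for a transposition, $s_i=s_{i,i+1}$, and $\zeta_i$ for the diagonal matrix with $\zeta$ in position $i$ and $1$ elsewhere. Put
\begin{equation}
e_{ij}=\frac{1}{r}\sum_{l=0}^{r-1} \zeta^{-lj}\zeta_i^l \quad \text{and} \quad \phi_i=\sum_{k<i}\sum_{l=0}^{r-1} \zeta_i^l s_{ik} \zeta_i^{-l}.
\end{equation}
A vector $v$ in a $W$-module has \emph{color} $\beta \in \{0,\dots,r-1\}^n$ if $\zeta_i v=\zeta^{\beta_i}v$ for all $i$.

The irreducible $W$-modules $S^\lambda$ are indexed by $r$-partitions $\lambda=(\lambda^0,\dots,\lambda^{r-1})$ of $n$. The vectors of non-increasing color in $S^\lambda$ form the module $S^{\lambda^{r-1}} \otimes \cdots \otimes S^{\lambda^0}$ for a Young subgroup, and as an $S_n$-module $S^\lambda$ is induced from it. For a standard tableau $T$ on $\lambda$, let $T(i)$ be the box containing $i$, let $\beta(T(i))$ be the index of its component, and let $\ct(T(i))$ be its column number minus its row number. Then $S^\lambda$ has a basis $v_T$ with
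\begin{equation} \label{JM}
\zeta_i v_T=\zeta^{\beta(T(i))}v_T \quad \text{and} \quad \phi_i v_T=r \ct(T(i)) v_T
\end{equation}
(see \cite{Gri}, Theorem 3.1).

Let $c$ be a conjugation invariant function on the reflections of $W$, with value $c_0$ on $s_{12}$ and $c_l$ on $\zeta_1^l$ for $1 \leq l \leq r-1$. For a reflection $s$ let $\alpha_s$ be a linear form vanishing on its hyperplane. The Gaudin elements of \cite{BoRo} at a point $x \in \CC^n$ off the hyperplanes are the commuting elements
\begin{equation} \label{BR def}
\sum_s \det(s)\, c(s)\, \frac{\partial \alpha_s/\partial x_i}{\alpha_s(x)}\, s \quad \text{for $1 \leq i \leq n$.}
\end{equation}
Fix a generic $x$. For a joint eigenvalue $h$ of these elements on $\CC W$, let $S^\lambda_h$ be the corresponding generalized eigenspace in $S^\lambda$. The \emph{cellular characters} are the characters
\begin{equation}
\sum_\lambda \dim(S^\lambda_h)\, \chi^\lambda.
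\end{equation}
This is the definition used in \cite{Lac}, where it is phrased over the field $\CC(x)$. Its relation to left cells is explained in \cite{BoRo}.

If $c_0=0$, the elements \eqref{BR def} are diagonal in the basis $v_T$ and \eqref{JM} gives the answer. We assume from now on that $c_0 \neq 0$. Multiplying \eqref{BR def} by $-x_i/rc_0$ gives
\begin{equation} \label{G def}
G_i(x)=\sum_{j=0}^{r-1} a_j e_{ij}+\frac{1}{r}\sum_{k \neq i}\sum_{l=0}^{r-1} \frac{x_i}{x_i-\zeta^l x_k}\, \zeta_i^l s_{ik}\zeta_i^{-l},
\end{equation}
where $a_j=-(rc_0)^{-1}\sum_{l=1}^{r-1}\zeta^{l(j+1)}c_l$. A common shift of the $a_j$ changes $G_i(x)$ by a scalar, so we allow any $a \in \CC^r$.

The \emph{spectrum} of $n$ commuting operators on a finite dimensional space $M$ is the formal sum $\sum_{h \in \CC^n} \dim(M_h)[h]$. It is additive in exact sequences and depends continuously on the operators. We write $\Treg$ for the set of $z \in (\CC^\times)^n$ with distinct coordinates. The notation $z \to \infty$ means that all the ratios $z_i/z_{i+1}$ tend to $0$.

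\section{The graded Hecke algebra and two bases of $\CC[U]$.} \label{bases section}

This section is a review. The graded Hecke algebra $\HH_n$ is generated by $\CC S_n$ and commuting elements $u_1,\dots,u_n$ with
\begin{equation}
u_{i+1}=s_iu_is_i+s_i \quad \text{and} \quad s_iu_k=u_ks_i \quad \text{for $k \neq i,i+1$.}
\end{equation}
Symmetric polynomials in the $u_i$ are central. All modules will be finite dimensional. We write $M \times M'$ for the induction product, and $M[\ep]$ for $M$ with each $u_i$ increased by $\ep \in \CC$. For a partition $\mu$, the module $S^\mu[s]$ is the Specht module with $u_1$ acting by $s$.

Fix $N$, let $g_{ij}$ ($i<j$) be the matrix entries on $U$, and put $\deg g_{ij}=j-i$. For $1 \leq s \leq N-1$ and a partition $\mu$ with at most $s$ rows and $N-s$ columns, let $\Delta_{\mu,s}$ be the minor with rows $1,\dots,s$ and columns $s+1-i+\mu_i$ for $1 \leq i \leq s$, taken in increasing order. Thus $\Delta_{(m),s}=g_{s,s+m}$. The \emph{size} of a monomial in the $g_{ij}$ is the sum of $(j-i)^2$ over its factors. Let $\mathcal{C}_N$ consist of the $\HH_n$-modules, for all $n$, on which every eigenvalue of every $u_i$ lies in $\{1,\dots,N-1\}$. The next theorem is due to Zelevinsky \cite{Zel} and Ariki \cite{Ari}; see \cite{LNT} for this formulation and \cite{Lus} for the passage to graded Hecke algebras.

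\begin{theorem} \label{Hecke theorem}
There is an isomorphism $M \mapsto [M]$ from the Grothendieck ring of $\mathcal{C}_N$ onto $\ZZ[U]=\ZZ[g_{ij}]$ with $[S^\mu[s]]=\Delta_{\mu,s}$. The classes of the simple modules form the dual canonical basis. The simple modules $D(\mm)$ are indexed by the monomials $\mm$, in such a way that $[D(\mm)]$ is $\mm$ plus a combination of monomials of larger size.
\end{theorem}

For an $r$-partition $\lambda$ and $a \in \CC^r$ put
\begin{equation}
M_\lambda=S^{\lambda^{r-1}}[a_{r-1}] \times \cdots \times S^{\lambda^0}[a_0].
\end{equation}
Suppose the $a_j$ are integers between $n$ and $N-n$, so that $[M_\lambda]=\Delta_\lambda$. Leclerc and Miyachi consider the irreducible submodule of $\bigotimes_j \bigwedge^{a_j}\CC^N$ generated by the highest weight vector, and expand its canonical basis in the standard basis, which is indexed by $r$-partitions. The coordinate function indexed by $\lambda$ restricts to $\Delta_\lambda$ when the dual of this submodule is embedded in $\CC[U]$. Their \emph{constructible characters} are therefore the non-zero characters among
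\begin{equation} \label{constructible}
\pi_D=\sum_\lambda [M_\lambda:D]\, \chi^\lambda \quad \text{for $D$ simple,}
\end{equation}
and these are linearly independent.

We now describe MV cycles. A \emph{lattice} is a $\CC[t]$-submodule $L \subseteq \CC[t]^N$ of finite codimension. Put $E=\CC[t]^N/L$ and let $v_1,\dots,v_N \in E$ be the images of the standard basis. The \emph{support} of $L$ is the set of eigenvalues of $t$ on $E$. We write $L[\ep]$ for the lattice obtained by substituting $t-\ep$ for $t$. Let $E_{\leq k}$ and $E_{\geq k}$ be the submodules generated by the $v_i$ with $i \leq k$ and $i \geq k$, and let $P_k^+$ and $P_k^-$ be the characteristic polynomials of $t$ on $E_{\leq k}/E_{\leq k-1}$ and $E_{\geq k}/E_{\geq k+1}$.

Let $\omega_s=(1^s,0^{N-s})$, and let $\Lambda$ be a sum of $\omega_s$'s with $1 \leq s \leq N-1$. An \emph{MV cycle of type $\Lambda$} and weight $\nu \in \ZZ^N$ is an irreducible component $Z$ of the closure of
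\begin{equation*}
\Big\{L \ \Big| \ E \cong \bigoplus_k \CC[t]/(t^{\Lambda_k}) \ \text{and} \ \deg P_k^-=\nu_k \ \text{for all $k$} \Big\}.
\end{equation*}
It is a projective variety of dimension $\sum_k k(\nu_k-\Lambda_k)$, stable under the invertible diagonal matrices over $\CC[[t]]$. The subset $Z^\circ$ on which $P_k^+=t^{\Lambda_k}$ and $P_k^-=t^{\nu_k}$ for all $k$ is open and dense \cite{MiVi}.

Given MV cycles $Z'$ and $Z''$, their \emph{fusion family} $\XX$ is the closure of
\begin{equation*}
\{(L' \cap L''[\eta],\eta) \ | \ L' \in Z', \ L'' \in Z'', \ \eta \in \CC^\times\}
\end{equation*}
in the space of pairs consisting of a lattice and a number. It is projective over the $\eta$-line. Write $Z'*Z''$ for the divisor of $\eta$ on $\XX$. The following is proved in \cite{BKK}, where (c) is Theorem 7.11. The product was studied earlier in type $A$ in \cite{AnKo}.

\begin{theorem} \label{MV theorem}
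To each MV cycle $Z$ is attached a function $b_Z \in \CC[U]$, homogeneous of degree $\dim Z$, so that the following hold.
\begin{enumerate}[(a)]
\item The set $\BB$ of all the functions $b_Z$ is a basis of $\CC[U]$. If $\Lambda=\sum_j \omega_{s_j}$, the $b_Z$ with $Z$ of type $\Lambda$ are distinct and form a basis of the span $V_\Lambda$ of the products $\prod_j \Delta_{\mu^j,s_j}$.
\item The MV cycles of type $\omega_s$ are the Schubert varieties $Z_{\mu,s}$, of dimension $|\mu|$, in the Grassmannian of $s$-dimensional quotients of $\CC^N$. The function attached to $Z_{\mu,s}$ is $\Delta_{\mu,s}$.
\item If $Z'$ and $Z''$ have types $\Lambda'$ and $\Lambda''$, then $Z'*Z''=\sum m_Z Z$ is a sum of MV cycles of type $\Lambda'+\Lambda''$, and $b_{Z'}b_{Z''}=\sum m_Z b_Z$.
\end{enumerate}
\end{theorem}

\begin{lemma} \label{unitriangular}
The matrix expressing the dual canonical basis in terms of $\BB$ is unitriangular for suitable orderings, and $\BB$ is a $\ZZ$-basis of $\ZZ[U]$.
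\end{lemma}
\begin{proof}
This is the standard argument of \cite{BeKa}. Let $\partial_1,\dots,\partial_{N-1}$ be the derivations of $\CC[U]$ given by the Chevalley generators. Both bases are perfect (see \cite{BKK}). This implies that they contain $1$, and that if $b$ is a basis element and $k$ is maximal with $\partial_i^kb \neq 0$, then $\partial_i^kb/k!$ is a basis element which, together with $k$, determines $b$. Apply this operation to a non-zero homogeneous $f$ with $i=1,\dots,N-1,1,\dots$ until a constant is reached. The resulting sequence of exponents is the lexicographically largest of the sequences of the basis elements occurring in $f$, and the constant is the coefficient of that element. This proves the first assertion. The matrix has integer entries by parts (b) and (c) of Theorem~\ref{MV theorem}, which gives the second.
\end{proof}

\section{Gaudin elements and the Dunkl-Opdam subalgebra.} \label{Gaudin section}

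Put $\tilde u_i=u_i-\sum_{k<i}s_{ik}$, so that $w\tilde u_iw^{-1}=\tilde u_{w(i)}$ for $w \in S_n$. Following Cherednik \cite{Che}, for $z \in \Treg$ define
\begin{equation}
H_i(z)=\tilde u_i+\sum_{k \neq i}\frac{z_i}{z_i-z_k}s_{ik} \in \HH_n.
\end{equation}
These elements commute, because $[\tilde u_k,\tilde u_i]=[\tilde u_i,s_{ik}]=[s_{ik},\tilde u_k]$ and the elements $\sum_{k \neq i} s_{ik}/(z_i-z_k)$ commute. They tend to the $u_i$ as $z \to \infty$. Write $\Sp_z(M)$ for their spectrum on $M$.

\begin{proposition} \label{limit proposition}
Let $\lambda$ be an $r$-partition of $n$.
\begin{enumerate}[(a)]
\item If $z_i=x_i^r$, the spectrum of the $G_i(x)$ on $S^\lambda$ is $\Sp_z(M_\lambda)$.
\item As $z \to \infty$, the spectrum $\Sp_z(M_\lambda)$ tends to the sum, over the standard tableaux $T$ on $\lambda$, of the points $\big(a_{\beta(T(i))}+\ct(T(i))\big)_{1 \leq i \leq n}$.
\end{enumerate}
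\end{proposition}
\begin{proof}
Identify $M_\lambda$ with $S^\lambda$ as an induced $S_n$-module. If $v$ has color $\beta$ then
\begin{equation} \label{u tilde}
\tilde u_iv=a_{\beta_i}v-\sum_{k \,:\, \beta_k>\beta_i}s_{ik}v.
\end{equation}
Indeed, this holds by definition if $\beta$ is non-increasing, and both sides are $S_n$-equivariant. On the other hand $\zeta_i^ls_{ik}\zeta_i^{-l}v=\zeta^{l(\beta_k-\beta_i)}s_{ik}v$, so summing a geometric series gives
\begin{equation*}
G_i(x)v=a_{\beta_i}v+\sum_{k \neq i}\Big(\frac{x_k}{x_i}\Big)^{m_{ik}}\frac{z_i}{z_i-z_k}s_{ik}v,
\end{equation*}
where $m_{ik}$ is $\beta_i-\beta_k$ if $\beta_i \geq \beta_k$ and is $r+\beta_i-\beta_k$ otherwise. Let $X$ act on vectors of color $\beta$ by $\prod x_i^{\beta_i}$. Then $X^{-1}s_{ik}Xv=(x_i/x_k)^{\beta_i-\beta_k}s_{ik}v$. Since $z_k/(z_i-z_k)=z_i/(z_i-z_k)-1$, comparison with \eqref{u tilde} shows that $X^{-1}G_i(x)X=H_i(z)$. This proves (a). As $z \to \infty$ the element $G_i(x)$ tends to $\sum_j a_je_{ij}+\phi_i/r$, so (b) follows from \eqref{JM}.
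\end{proof}

\begin{remark}
In the standard module of \cite{Gri}, the vectors $x^\beta \otimes v$ with $v$ of color $\beta$ span a subspace stable under $S_n$ and the Dunkl-Opdam elements. This resembles the construction of $M_\lambda$ and of the operator $X$. Up to normalization, the eigenvalues in (b) are those of Theorem 5.1 of \cite{Gri} at $\kappa=0$.
\end{remark}

For $z \in \Treg$ and $h \in \CC^n$, let $Y(z,h)$ be the $n$ by $n$ matrix with
\begin{equation}
Y_{ii}=h_i \quad \text{and} \quad Y_{ik}=-\frac{z_i}{z_i-z_k} \quad \text{for $i \neq k$.}
\end{equation}
This is the trigonometric Calogero-Moser matrix. The way it arises in the next proof goes back to \cite{EtGi}.

\begin{lemma} \label{Lax lemma}
If $h$ occurs in $\Sp_z(M)$, and $\prod_k(u-u_k)$ acts on $M$ by the scalar polynomial $\chi(u)$, then $\det(u-Y(z,h))=\chi(u)$.
\end{lemma}
\begin{proof}
Filter $\HH_n$ by degree in the $u_i$. The associated graded algebra is $\CC[u_1,\dots,u_n] \rtimes S_n$, and $H_i=H_i(z)$ has symbol $u_i$. Hence $\HH_n=\CC S_n \otimes \CC[H_1,\dots,H_n]$. The symbol of a central element is a polynomial in the $u_i$, and the same holds for any element commuting with the $H_i$. By induction on the degree, such elements lie in $\CC[H_1,\dots,H_n]$. Thus $\prod_k(u-u_k)=\Phi(u;H_1,\dots,H_n)$ for a polynomial $\Phi$, monic of degree $n$ in $u$. Applying this to an eigenvector gives $\chi(u)=\Phi(u;h)$.

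It remains to show that $\Phi(u;h)=\det(u-Y(z,h))$ for all $h \in \CC^n$. The module $\HH_n/\sum_i\HH_n(H_i-h_i)$ has basis $wv$ for $w \in S_n$, where $v$ is the image of $1$. Since $\prod_k(u_1-u_k)=0$, it is killed by $\Phi(u_1;h)$. The vectors $f_i=\sum_{w(i)=1}wv$ are linearly independent, and
\begin{equation*}
u_1f_i=\sum_{w(i)=1}w\tilde u_iv=h_if_i-\sum_{k \neq i}\frac{z_i}{z_i-z_k}f_k=\sum_kY_{ik}f_k.
\end{equation*}
So $\Phi(Y;h)=0$. This proves the identity on the dense set of $h$ for which $Y$ has distinct eigenvalues, and hence for all $h$.
\end{proof}

\section{Lattices and Wronskians.} \label{lattice section}

Call a finite subset of $\CC$ \emph{non-resonant} if no two of its elements differ by a non-zero integer. Let $L$ be a lattice of codimension $d$ with non-resonant support. Define
\begin{equation}
F(w)=\sum_{k=1}^N e^{(t+k)w}v_k \in E \quad \text{and} \quad V_L=\{\xi \circ F \ | \ \xi \in E^*\}.
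\end{equation}
With $y=e^w$, the Wronskian of $F$ is $e^{\tr(t)w}W_L(y)$, where
\begin{equation} \label{W def}
W_L(y)=\bigwedge_{i=0}^{d-1}\Big(\sum_k y^k(t+k)^iv_k\Big) \in \det(E) \otimes \CC[y].
\end{equation}
Put $P_0(u)=\prod_kP_k^+(u-k)$ and $P_\infty(u)=\prod_kP_k^-(u-k)$.

\begin{lemma} \label{operator lemma}
\begin{enumerate}[(a)]
\item The space $V_L$ has dimension $d$. Among lattices supported in a given non-resonant set, it determines $L$.
\item The monic differential operator $\DD$ of order $d$ in $w$ with kernel $V_L$ has coefficients rational in $y$. It tends to $P_0(\partial_w)$ as $y \to 0$ and to $P_\infty(\partial_w)$ as $y \to \infty$.
\item The lowest and highest powers of $y$ in $W_L$ have exponents $\sum_k k\deg P_k^+$ and $\sum_k k \deg P_k^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
As a functional on $\CC[t]^N$, an element $\xi \in E^*$ has the form
\begin{equation*}
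(f_1,\dots,f_N) \mapsto \sum_{\ep,k,m} c_{\ep,k,m}f_k^{(m)}(\ep),
\end{equation*}
with $\ep$ running over the support. Then $\xi \circ F=\sum c_{\ep,k,m}w^me^{(\ep+k)w}$. The exponents $\ep+k$ are distinct, so $\xi \circ F$ determines the functional $\xi$. This proves (a).

By Cramer's rule the coefficients of $\DD$ are ratios of determinants like \eqref{W def}, so they are rational in $y$. Suppose $\xi$ is supported at $\ep$ and vanishes on $E_{\leq k-1}$. Then
\begin{equation*}
\xi \circ F=e^{(\ep+k)w}\big(q(w)+y \cdot (\text{a polynomial in $w$ and $y$})\big)
\end{equation*}
for a polynomial $q$ depending only on the restriction of $\xi$ to $E_{\leq k}$. The module $E_{\leq k}/E_{\leq k-1}$ is generated by $v_k$, so $q$ runs over all polynomials of degree less than the multiplicity of $\ep$ as a root of $P_k^+$. Hence $V_L$ has a basis whose leading terms as $y \to 0$ are a basis of the kernel of $P_0(\partial_w)$. The determinants in Cramer's rule have the same asymptotics for these two bases. This gives the assertions of (b) and (c) at $y=0$. The argument at $y=\infty$ is the same, using $E_{\geq k}$.
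\end{proof}

Write $\one$ for the column vector with all entries $1$.

\begin{lemma} \label{h lemma}
Suppose the non-zero roots $z_1,\dots,z_n$ of $W_L$ are simple. There is a point $h=h(L) \in \CC^n$, depending regularly on $L$ and $z$, such that $Y=Y(z,h)$ satisfies
\begin{equation} \label{two equations}
P_0(Y)\one=0 \quad \text{and} \quad \frac{\det(u-1-Y)}{\det(u-Y)}=\frac{P_\infty(u)}{P_0(u)}.
\end{equation}
Among lattices supported in a given non-resonant set, $L$ is determined by $z$, $h$ and $P_0$.
\end{lemma}
\begin{proof}
The coefficients of $\DD$ have at most simple poles at the $z_i$ and no other poles. Thus there are polynomials $R_i(u)$ with
\begin{equation} \label{symbol}
e^{-uw}\DD e^{uw}=P_0(u)+\sum_{i=1}^n\frac{y}{y-z_i}R_i(u).
\end{equation}
The coefficient of $\partial_w^{d-1}$ in $\DD$ is minus the logarithmic derivative of the Wronskian, so $R_i$ has leading term $-u^{d-1}$.

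Choose $w_i$ with $e^{w_i}=z_i$. For $f$ holomorphic near $w_i$, the residue and the constant term of $\DD f$ at $w_i$ are linear forms in $f(w_i),\dots,f^{(d)}(w_i)$. The first is non-zero, and both vanish on $V_L$. The derivative of the Wronskian is $F \wedge \cdots \wedge F^{(d-2)} \wedge F^{(d)}$ and is non-zero at $w_i$. So the image of $V_L$ in this $(d+1)$-dimensional space of jets is a hyperplane, and the constant term is a fixed multiple of the residue. Call the multiple $h_i+\frac12$.

Now take $f=e^{uw}$ and use the expansion $y/(y-z_i)=(w-w_i)^{-1}+\frac12+\cdots$. We obtain
\begin{equation} \label{R equation}
(u-h_i)R_i(u)+\sum_{k \neq i}\frac{z_i}{z_i-z_k}R_k(u)=-P_0(u).
\end{equation}
The coefficient of $u^{d-1}$ shows that $h_i$ is regular in $L$ and $z$. In matrix form \eqref{R equation} reads $R(u)=-P_0(u)(u-Y)^{-1}\one$. Hence $z$, $h$ and $P_0$ determine $\DD$, and therefore $V_L$ and $L$. Since $(P_0(u)-P_0(Y))(u-Y)^{-1}$ is a polynomial in $u$, the fact that $R(u)$ is a polynomial is equivalent to $P_0(Y)\one=0$.

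Finally, let $y \to \infty$ in \eqref{symbol}:
\begin{equation*}
\frac{P_\infty(u)}{P_0(u)}=1-\one^t(u-Y)^{-1}\one=\frac{\det(u-Y-\one\one^t)}{\det(u-Y)}.
\end{equation*}
With $\hat z=\text{diag}(z_1,\dots,z_n)$ one has $Y+\one\one^t=\hat z^{-1}Y\hat z+1$, and \eqref{two equations} follows.
\end{proof}

A \emph{configuration} is a list $\bZ=(Z_1,\ep_1;\dots;Z_m,\ep_m)$ of MV cycles $Z_j$ and of numbers $\ep_j$ that are distinct modulo $\ZZ$. The lattices $\bigcap_jL_j[\ep_j]$ with $L_j \in Z_j$ form a variety $|\bZ| \cong \prod_j Z_j$. Let $n$ be its dimension. By Lemma~\ref{operator lemma}(c), applied on $\prod Z_j^\circ$ and extended by continuity, each $W_L$ is a fixed power of $y$ times a non-zero polynomial of degree at most $n$. We obtain a morphism
\begin{equation}
\Wr:|\bZ| \longrightarrow \PP^n \quad \text{with} \quad \Wr^*\mathcal{O}(1)=\det(E).
\end{equation}
The bundle $\det(E)$ defines the Pl\"ucker embedding, so it is ample, and $\Wr$ is finite and surjective.

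Regard $z \in \Treg$ as the point $\prod(y-z_i)$ of $\PP^n$. Its fiber lies in $\prod Z_j^\circ$. Indeed, off this set one of the numbers $\dim E_{\leq k}$ or $\dim E_{\geq k}$ drops, so by Lemma~\ref{operator lemma}(c) $W_L$ has fewer than $n$ non-zero roots. Define
\begin{equation}
\Sp_z(\bZ)=\sum_{L \in \Wr^{-1}(z)}(\text{local degree of $\Wr$ at $L$})\,[h(L)],
\end{equation}
and extend this definition multilinearly to integer combinations of MV cycles.

\section{Spectrum of the Gaudin elements.} \label{spectrum section}

We begin with the case in which an eigenvalue is determined by its limit.

\begin{lemma} \label{row lemma}
Let $\ep_1,\dots,\ep_m$ be distinct modulo $\ZZ$, and let $0 \leq n_j \leq N-s_j$. Put
\begin{equation*}
M=S^{(n_1)}[s_1+\ep_1] \times \cdots \times S^{(n_m)}[s_m+\ep_m] \quad \text{and} \quad \bZ=(Z_{(n_1),s_1},\ep_1;\dots;Z_{(n_m),s_m},\ep_m).
\end{equation*}
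Then $\Sp_z(M)=\Sp_z(\bZ)$ for all $z \in \Treg$.
\end{lemma}
\begin{proof}
Let $n=\sum n_j$, and let $C$ be the set of numbers $s_j+\ep_j+i$ with $0 \leq i<n_j$. These $n$ numbers are distinct. Call an ordering of $C$ \emph{standard} if $s_j+\ep_j+i$ comes after $s_j+\ep_j+i-1$ whenever $i>0$. The standard orderings are the content vectors of the standard tableaux on $((n_1),\dots,(n_m))$, and there are $n!/\prod n_j!$ of them.

Every $h$ occurring on either side satisfies
\begin{equation} \label{system}
\det(u-Y(z,h))=\prod_{c \in C}(u-c).
\end{equation}
For $\Sp_z(M)$ this is Lemma~\ref{Lax lemma}. For $\Sp_z(\bZ)$ we have
\begin{equation*}
P_0(u)=\prod_j\prod_{k=1}^{s_j}(u-k-\ep_j) \quad \text{and} \quad \frac{P_\infty(u)}{P_0(u)}=\prod_j\frac{u-s_j-n_j-\ep_j}{u-s_j-\ep_j}=\prod_{c \in C}\frac{u-1-c}{u-c}.
\end{equation*}
A monic polynomial $\chi$ is determined by $\chi(u-1)/\chi(u)$, so \eqref{system} follows from \eqref{two equations}.

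As $z \to \infty$, the entries of $Y$ above the diagonal tend to $0$ and those below tend to $-1$. In the limit the solutions of \eqref{system} are the $n!$ orderings of $C$, and they are simple. The top degree terms of the equations are the elementary symmetric functions of $h$, so the solutions stay bounded. Hence for $z$ near the limit there is exactly one solution near each ordering, and there are no others. By Proposition~\ref{limit proposition}(b), $\Sp_z(M)$ is the sum of the solutions near the standard orderings.

Suppose an ordering $h$ satisfies $P_0(Y)\one=0$ for the limiting matrix $Y$. Then the limiting form of \eqref{R equation}, namely $(u-h_i)R_i+\sum_{k<i}R_k=-P_0$, has a polynomial solution. It follows by induction on $i$ that
\begin{equation*}
P_0(u)+\sum_{k \leq i}R_k(u)=P_0(u)\prod_{k \leq i}\frac{u-h_k-1}{u-h_k},
\end{equation*}
so the right side is a polynomial. Thus each $h_i$ is either a root of $P_0$ or equal to $h_k+1$ for some $k<i$. The only elements of $C$ that are roots of $P_0$ are the $s_j+\ep_j$, so $h$ is standard. By continuity, for $z$ near the limit every point of $\Sp_z(\bZ)$ lies near a standard ordering, and so occurs in $\Sp_z(M)$.

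Now $|\bZ|=\prod\PP^{n_j}$ and $\det(E)=\mathcal{O}(1,\dots,1)$, so $\Wr$ has degree $n!/\prod n_j!$. Off the branch locus its fiber has this many points, and their images $h(L)$ are distinct by Lemma~\ref{h lemma}. Therefore $\Sp_z(M)=\Sp_z(\bZ)$ on a non-empty subset of $\Treg$ that is open in the classical topology. The sum of any polynomial in $h$ over either side is a regular function on $\Treg$, so equality holds everywhere.
\end{proof}

Fix $n$ and put $\Lambda=n(\omega_1+\cdots+\omega_{N-1})$. By inserting factors $\Delta_{\emptyset,s}=1$ we see that every monomial of degree at most $n$ lies in $V_\Lambda$. So each $b \in \BB$ of degree at most $n$ comes from a unique MV cycle $Z_b$ of type $\Lambda$. For a module $M$ in $\mathcal{C}_N$ over $\HH_k$ with $k \leq n$, put $\cyc(M)=\sum_b m_b(M)Z_b$.

\begin{theorem} \label{spectrum theorem}
Let $M_j$ be an $\HH_{n_j}$-module in $\mathcal{C}_N$ for $1 \leq j \leq m$, with $\sum n_j=n$, and let $\ep_1,\dots,\ep_m$ be distinct modulo $\ZZ$. Then for all $z \in \Treg$,
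\begin{equation} \label{main equation}
\Sp_z\big(M_1[\ep_1] \times \cdots \times M_m[\ep_m]\big)=\Sp_z\big(\cyc(M_1),\ep_1;\dots;\cyc(M_m),\ep_m\big).
\end{equation}
\end{theorem}
\begin{proof}
A \emph{word} is a non-empty list of pairs $(s,k)$ with $1 \leq s \leq N-1$ and $0 \leq k \leq N-s$. Its module is the product of the $S^{(k)}[s]$ and its type is the sum of the $\omega_s$. Its cycle is the combination of MV cycles of that type which represents $\prod\Delta_{(k),s}$.

Both sides of \eqref{main equation} are multilinear in the classes $[M_j]$, and each $[M_j]$ is an integer combination of classes of words of type $\Lambda$. So it suffices to prove \eqref{main equation} for the modules and cycles of $m$ words of arbitrary types. We use induction on the total number of letters minus $m$. If this is zero, the assertion is Lemma~\ref{row lemma}.

Otherwise one of the words, say the first, is the concatenation of two words with modules $M'$ and $M''$. For small $\eta \neq 0$ the inductive hypothesis applies to
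\begin{equation*}
M'[\ep_1] \times M''[\ep_1+\eta] \times M_2[\ep_2] \times \cdots \times M_m[\ep_m].
\end{equation*}
As $\eta \to 0$ the spectrum of this module tends to the left side of \eqref{main equation}. By Theorem~\ref{MV theorem}(c), it remains to show that for MV cycles $Z',Z'',Z_2,\dots,Z_m$,
\begin{equation} \label{fusion limit}
\lim_{\eta \to 0}\Sp_z(Z',\ep_1;Z'',\ep_1+\eta;Z_2,\ep_2;\dots)=\Sp_z(Z'*Z'',\ep_1;Z_2,\ep_2;\dots).
\end{equation}

Let $\XX$ be the fusion family of $Z'$ and $Z''$. After shifting supports, $\XX \times Z_2 \times \cdots \times Z_m$ is a family of lattices supported in $\{\ep_1,\ep_1+\eta,\ep_2,\dots,\ep_m\}$. This set is non-resonant for all $\eta$ in a small disc $\Omega$ about $0$. So $(\Wr,\eta)$ is a proper map with finite fibers from the part of the family over $\Omega$ onto the manifold $\PP^n \times \Omega$. By conservation of number (\cite{Ful}, Chapter 10), its fiber over $(z,\eta)$, counted with local degrees, varies continuously with $\eta$. The fiber over $(z,0)$ may be computed by first taking the divisor of $\eta$, which is $(Z'*Z'') \times Z_2 \times \cdots \times Z_m$, and then taking the fiber of $\Wr$. Since $h(L)$ is continuous, \eqref{fusion limit} follows.
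\end{proof}

Keep the $\ep_j$ fixed. For a tuple $\bb=(b_1,\dots,b_m)$ of elements of $\BB$ of total degree $n$, let $\bZ_\bb=(Z_{b_1},\ep_1;\dots;Z_{b_m},\ep_m)$, and let $\Sigma_\bb(z)$ be the set of points occurring in $\Sp_z(\bZ_\bb)$. It is non-empty.

\begin{lemma} \label{disjoint lemma}
For generic $z$ the sums $\Sp_z(\bZ_\bb)$ are multiplicity free and the sets $\Sigma_\bb(z)$ are pairwise disjoint.
\end{lemma}
\begin{proof}
The $|\bZ_\bb|$ are finitely many distinct irreducible varieties of dimension $n$. A generic $z$ avoids the branch loci of their Wronski maps and the images of their pairwise intersections. All the lattices over $z$ have the same support and the same $P_0$, because all the cycles have type $\Lambda$. By Lemma~\ref{h lemma} they are separated by $h$.
\end{proof}

Theorem~\ref{intro spectrum} is the case $m=1$, $\ep_1=0$ of Theorem~\ref{spectrum theorem} and Lemma~\ref{disjoint lemma}.

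\begin{corollary} \label{positivity}
Let $D$ be a simple module in $\mathcal{C}_N$.
\begin{enumerate}[(a)]
\item The integers $m_b(D)$ are non-negative.
\item We have $[D] \in \BB$ exactly if $\Sp_z(D)$ is multiplicity free for generic $z$ and the variety of pairs $(z,h)$ with $h$ in $\Sp_z(D)$ is irreducible modulo $S_n$. In particular, this property is unaffected by enlarging $N$ or shifting $D$ by an integer.
\end{enumerate}
\end{corollary}
\begin{proof}
The $m_b(D)$ are dimensions of generalized eigenspaces, which gives (a). Modulo $S_n$, the variety in (b) is the union of the images of the irreducible varieties $Z_b \cap \Wr^{-1}(\Treg)$ with $m_b(D)>0$. These images have dimension $n$, and no two share a dense subset by Lemma~\ref{disjoint lemma}.
\end{proof}

Positivity as in (a) is expected in all simply laced types, where it should come from characteristic cycles; see \cite{Ler}.

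We can now compute the cellular characters. Given $a \in \CC^r$, divide $\{0,\dots,r-1\}$ into classes $J_1,\dots,J_m$ according to the value of $a_j$ modulo $\ZZ$. For $N$ large we may write $a_j=s_j+\ep_k$ for $j \in J_k$, with integers $n \leq s_j \leq N-n$. Define
\begin{equation}
m_\bb(\lambda)=\prod_{k=1}^m\Big(\text{coefficient of $b_k$ in $\prod_{j \in J_k}\Delta_{\lambda^j,s_j}$}\Big) \quad \text{and} \quad \gamma_\bb=\sum_\lambda m_\bb(\lambda)\chi^\lambda.
\end{equation}

\begin{theorem} \label{cell theorem}
Let $a \in \CC^r$ be arbitrary and put $\Lambda^k=\sum_{j \in J_k}\omega_{s_j}$.
\begin{enumerate}[(a)]
\item The cellular characters of $G(r,1,n)$ are the $\gamma_\bb$ for which $\bb$ has total degree $n$ and $b_k \in V_{\Lambda^k}$ for all $k$. They are linearly independent, and the other $\gamma_\bb$ are zero.
\item Suppose the $a_j$ are integers between $n$ and $N-n$. Then $\gamma_b=\sum_Dm_b(D)\pi_D$, and this expresses the cellular characters in terms of the constructible characters by a unitriangular matrix of non-negative integers.
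\item In the situation of (b), the two sets of characters coincide exactly if $[D] \in \BB$ for every composition factor $D$ of every $M_\lambda$.
\end{enumerate}
\end{theorem}
\begin{proof}
The composition factors of an induction product do not depend on the order of the factors. So Proposition~\ref{limit proposition}(a) and Theorem~\ref{spectrum theorem} show that the spectrum of the $G_i(x)$ on $S^\lambda$ is $\sum_\bb m_\bb(\lambda)\Sp_z(\bZ_\bb)$. By Lemma~\ref{disjoint lemma}, for generic $x$ each eigenvalue $h$ lies in exactly one $\Sigma_\bb(z)$, and then $\dim S^\lambda_h=m_\bb(\lambda)$. Thus the cellular characters are the non-zero $\gamma_\bb$. The remaining claims in (a) follow from Theorem~\ref{MV theorem}(a).

The formula in (b) follows from $[M_\lambda]=\sum_D[M_\lambda:D][D]$. Here $m=1$. The $b$ with $\gamma_b \neq 0$ and the $[D]$ with $\pi_D \neq 0$ are two bases of the degree $n$ part of $V_{\Lambda^1}$. Their transition matrix is unitriangular by the proof of Lemma~\ref{unitriangular}, and non-negative by Corollary~\ref{positivity}. Since the constructible characters are linearly independent, the two sets of characters coincide exactly if this matrix is the identity, which is (c).
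\end{proof}

\section{Cluster monomials} \label{cluster section}

The ring $\CC[U]$ is a cluster algebra, with initial cluster consisting of the minors $\Delta_{(j^s),s}$ for $j,s \geq 1$ and $j+s \leq N$ (see \cite{BFZ} and \cite{GLS}). The minors with $j+s=N$ are frozen. They are not inverted, and we count them as members of every cluster. We use two facts. Every element of $\CC[U]$ is a Laurent polynomial in each cluster, and every cluster monomial belongs to the dual canonical basis (\cite{KKKO}, \cite{Qin}).

\begin{theorem} \label{cluster theorem}
Every cluster monomial belongs to $\BB$.
\end{theorem}
\begin{proof}
By Lemma~\ref{unitriangular}, a cluster monomial proportional to an element of $\BB$ belongs to $\BB$. Call a cluster \emph{good} if all of its monomials belong to $\BB$.

We first show that the initial cluster is good. Let $\mathcal{G}_l$ be the set of lattices with $v_k=0$ for $k>l$. If $j+s=l$ then $Z_{(j^s),s}$ consists of all $L \in \mathcal{G}_l$ of codimension $s$ with $tE=0$. Let $Z \subseteq \mathcal{G}_l$ be an MV cycle, and consider the triples $(L',L,\eta)$ with
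\begin{equation*}
L' \in Z, \quad L \in \mathcal{G}_l, \quad (t-\eta)L' \subseteq L \subseteq L' \quad \text{and} \quad \dim L'/L=s.
\end{equation*}
They form a Grassmann bundle over $Z \times \CC$. Forgetting $L'$ is a proper map onto the fusion family of $Z$ and $Z_{(j^s),s}$. The fiber of that family at $\eta=0$ is therefore irreducible and contained in $\mathcal{G}_l$. Hence $b_Z\Delta_{(j^s),s}$ is a multiple of $b_{Z'}$ for an MV cycle $Z' \subseteq \mathcal{G}_l$. Multiplying the factors of a monomial in order of increasing $j+s$ proves the claim.

Now let $X$ be a good cluster. As in \cite{HeLe}, the Laurent expansion in $X$ of any $b \in \BB$ has non-negative coefficients. Indeed, choose a monomial $f$ in $X$ so that $fb$ is a polynomial in $X$. This polynomial is the expansion of $fb$ in $\BB$, which is non-negative by Theorem~\ref{MV theorem}(c).

Let $X'$ be obtained from $X$ by a mutation $xx'=f_++f_-$, where $f_+$ and $f_-$ are distinct monomials in $X \cap X'$. A monomial in $X'$ has the form
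\begin{equation*}
f=f_0\,(x')^k=f_0\,x^{-k}(f_++f_-)^k,
\end{equation*}
with $f_0$ a monomial in $X \cap X'$. By Corollary~\ref{positivity}(a), $f$ is a non-negative combination of elements of $\BB$. Let $b$ be one that occurs. No cancellation is possible among the Laurent expansions in $X$, so every Laurent monomial of $b$ occurs in $f$. Thus
\begin{equation*}
b=f \cdot \frac{q(\theta)}{(1+\theta)^k}, \quad \text{where $\theta=f_-/f_+$}
\end{equation*}
and $q$ is a polynomial of degree at most $k$. But $b/f$ is a Laurent polynomial in $X'$, and the non-constant Laurent monomial $\theta$ takes the value $-1$ on the torus. So $q(\theta)/(1+\theta)^k$ has no pole at $\theta=-1$ and must be constant. Hence $X'$ is good, and by induction so is every cluster.
\end{proof}

By Corollary~\ref{positivity}(b), the Gaudin elements at a generic point therefore have simple spectrum on every simple module whose class is a cluster monomial.

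\section{A counterexample for $G(4,1,16)$} \label{example section}

Throughout this section $N=6$. We use the following result of Leclerc \cite{Lec}. Let $\mm=g_{13}g_{25}g_{34}g_{46}$, the monomial of the multisegment $[1,2]+[2,4]+[3,3]+[4,5]$. Then
\begin{equation} \label{Leclerc}
[D(\mm)]^2=[D_1]+[D_2] \quad \text{with $D_1$ and $D_2$ simple and not isomorphic.}
\end{equation}

\subsection{Coordinates}
A lattice is generated by the columns of its Hermite normal form. This is the unique upper triangular matrix with diagonal $P_1^+,\dots,P_N^+$ whose other entries in row $k$ have degree less than $\deg P_k^+$. Dividing row $k$ by $P_k^+$ gives a unitriangular matrix $g(t)$ of rational functions with $g(\infty)=1$. This provides coordinates on a dense open subset of each MV cycle. It also provides coordinates on an open subset of each fusion family that meets every component of the fiber $\eta=0$.

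For $\eta \neq 0$, a matrix $g$ with poles only at $0$ and $\eta$ lies in the fusion family of $Z'$ and $Z''$ exactly if there are $g' \in Z'$ and $g'' \in Z''$ with $g'(t)^{-1}g(t)$ regular at $0$ and $g''(t-\eta)^{-1}g(t)$ regular at $\eta$. Here we have used the stability of MV cycles under diagonal matrices over $\CC[[t]]$. For $2$ by $2$ blocks write
\begin{equation*}
\la F_1,F_2,F_3\ra=\begin{pmatrix}1&F_1&F_2\\0&1&F_3\\0&0&1\end{pmatrix}.
\end{equation*}
With $A$, $B$, $C$ running over all constant blocks, the cycles $Z_{(2,2),2}$, $Z_{(2,2),4}$, $Z_{(4,4),2}$ and $Z_{(2^4),4}$ are given respectively by
\begin{equation*}
\la A/t,0,0\ra, \quad \la 0,0,C/t\ra, \quad \la A/t,B/t,0\ra \quad \text{and} \quad \la 0,B/t,C/t\ra.
\end{equation*}
Write $\adj$ for the adjugate matrix, and let
\begin{equation*}
\Gamma=\{(A,B,C) \ | \ \text{rank}\,A=\text{rank}\,C=1, \ AC=0, \ \adj(A)B\adj(C)=0\}.
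\end{equation*}
The pairs $(A,C)$ form an irreducible variety of dimension $5$ and $B$ is subject to one linear condition, so $\Gamma$ is irreducible of dimension $8$. Let $Z$ be the closure of the set of $\la A/t,B/t,C/t\ra$ with $(A,B,C) \in \Gamma$.

\subsection{Two products}

\begin{lemma} \label{first product}
The variety $Z$ is an MV cycle, and $b_Z$ occurs in the expansion of $[D(\mm)]$.
\end{lemma}
\begin{proof}
For $\eta \neq 0$ the fusion family of $Z_{(2,2),2}$ and $Z_{(2,2),4}$ consists of the matrices
\begin{equation*}
\la A/t,B/t,C/(t-\eta)\ra \quad \text{with} \quad AC+\eta B=0.
\end{equation*}
On it $\adj(A)B\adj(C)=-\eta\det(B)$. So the fiber at $\eta=0$ is contained in the union of $\{C=0\}$, $\{A=0\}$ and $Z$. Where $A$ is invertible the family is the graph $C=-\eta A^{-1}B$, so $\{C=0\}$ occurs with multiplicity one, and likewise for $\{A=0\}$. Therefore
\begin{equation} \label{three terms}
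\Delta_{(2,2),2}\,\Delta_{(2,2),4}=\Delta_{(4,4),2}+\Delta_{(2^4),4}+f,
\end{equation}
where either $f=0$, or $Z$ is an MV cycle and $f$ is a positive integer multiple of $b_Z$.

Put $Q_{ij}=g_{i3}g_{3j}+g_{i4}g_{4j}-g_{i3}g_{34}g_{4j}$ for $i \in \{1,2\}$ and $j \in \{5,6\}$. The left side of \eqref{three terms} is $\det(Q_{ij})$, and the two minors on the right are $\det(g_{ij})$ and $\det(g_{ij}-Q_{ij})$. Hence
\begin{equation*}
f=g_{26}Q_{15}-g_{16}Q_{25}-g_{25}Q_{16}+g_{15}Q_{26}-2(g_{15}g_{26}-g_{16}g_{25}).
\end{equation*}
The monomial $\mm$ has size $18$ and occurs in $f$ with coefficient $1$, and all the other monomials have size at least $22$. Since $b_Z \in \ZZ[U]$, it follows that $f=b_Z$.

By Corollary~\ref{positivity}(a) and \eqref{three terms}, some composition factor $D$ of $S^{(2,2)}[2] \times S^{(2,2)}[4]$ has class $b_Z+\delta\Delta_{(4,4),2}+\delta'\Delta_{(2^4),4}$ with $\delta,\delta' \in \{0,1\}$. The monomials of $\Delta_{(4,4),2}$ have size at least $32$, while the smallest monomial of $\Delta_{(2^4),4}$ is $g_{13}g_{24}g_{35}g_{46}$, of size $16$. If $\delta'=1$, then $D$ would have the same smallest monomial as the simple module $S^{(2^4)}[4]$ but a different class, contrary to Theorem~\ref{Hecke theorem}. So $\delta'=0$ and $D=D(\mm)$.
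\end{proof}

\begin{lemma} \label{second product}
Some element of $\BB$ has coefficient at least $2$ in $b_Z^2$.
\end{lemma}
\begin{proof}
Let $\eta \neq 0$ and let $(A,B,C)$ and $(A',B',C')$ be in $\Gamma$. We claim that
\begin{equation*}
g=\Big\la \frac At+\frac{A'}{t-\eta},\ \frac Bt+\frac{B'}{t-\eta},\ \frac Ct+\frac{C'}{t-\eta}\Big\ra
\end{equation*}
lies in the fusion family of $Z$ with itself. Since $\adj(A)A=0$, the triple $(A,B+AC'/\eta,C)$ is in $\Gamma$. If $g'$ is the corresponding point of $Z$, then $AC=0$ implies that $(g')^{-1}g$ is regular at $0$. The condition at $\eta$ is checked in the same way.

As $\Gamma$ is stable under scaling, the family therefore contains every matrix whose three blocks are the quotients by $t(t-\eta)$ of linear matrix polynomials $\mathsf A,\mathsf B,\mathsf C$ with $(\mathsf A,\mathsf B,\mathsf C) \in \Gamma$ at $t=0$ and at $t=\eta$. Take
\begin{equation*}
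\mathsf A=A_1(t-\eta\Pi), \quad \mathsf B=A_1(B_0+tB_1)C_1 \quad \text{and} \quad \mathsf C=(t-\eta(1-\Pi))C_1,
\end{equation*}
where $A_1$ and $C_1$ are invertible and $\Pi$ is a projection of rank one. The rank conditions and the equation $\mathsf{AC}=0$ hold at both points. Since $\adj(\Pi)=1-\Pi$, the remaining conditions are
\begin{equation*}
(1-\Pi)B_0\Pi=0 \quad \text{and} \quad \Pi(B_0+\eta B_1)(1-\Pi)=0.
\end{equation*}
They say that the image of $\Pi$ is an eigenline of $B_0$ and its kernel is an eigenline of $B_0+\eta B_1$.

Let $B_0$ have distinct eigenvalues and let $\eta$ be small. We may take either eigenline of $B_0$ as the image, and the eigenline of $B_0+\eta B_1$ near the other one as the kernel. Both choices of $\Pi$ are holomorphic in the $17$ variables $(A_1,B_0,B_1,C_1,\eta)$, including at $\eta=0$. They give two distinct smooth branches of the $17$-dimensional fusion family. These branches meet $\eta=0$ in the same $16$-dimensional set, on which $\mathsf A=tA_1$ and $\mathsf C=tC_1$. Its closure is a component of $Z*Z$ of multiplicity at least $2$.
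\end{proof}

\subsection{Proof of Theorem~\ref{intro cells}(c)}
By Lemmas~\ref{first product} and \ref{second product}, Corollary~\ref{positivity}(a) and Theorem~\ref{MV theorem}(c), some element of $\BB$ has coefficient at least $2$ in $[D(\mm)]^2$. By \eqref{Leclerc}, the classes $[D_1]$ and $[D_2]$ cannot both belong to $\BB$. The proof of Lemma~\ref{first product} shows that $D_1$ and $D_2$ are composition factors of
\begin{equation*}
S^{(2,2)}[2] \times S^{(2,2)}[2] \times S^{(2,2)}[4] \times S^{(2,2)}[4].
\end{equation*}
After a shift by $s-2$, this module has the same class as $M_\lambda$, where $\lambda$ has $(2,2)$ in the four given positions and is empty elsewhere. Corollary~\ref{positivity}(b) allows us to make this shift and to enlarge $N$. Theorem~\ref{cell theorem}(c) now completes the proof. \qed

\section{The groups $G(r,p,n)$} \label{descent section}

Let $p$ divide $r$ and assume $n \geq 3$. A parameter $c$ for $G(r,p,n)$ extends by zero to a parameter for $G(r,1,n)$, and the two groups then have the same Gaudin elements \eqref{BR def}. Assume $c_0 \neq 0$. The proof of Theorem~\ref{cell theorem} gives $\dim S^\lambda_h=m_\bb(\lambda)$ for $h \in \Sigma_\bb(z)$, and hence the following.

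\begin{corollary}
In the cellular character of $G(r,p,n)$ attached to an eigenvalue $h \in \Sigma_\bb(z)$, the multiplicities of the irreducible constituents of the restriction of $S^\lambda$ add up to $m_\bb(\lambda)$.
\end{corollary}

By Clifford theory the number of these constituents divides both $p$ and $n$. So if $p$ and $n$ are coprime, the corollary determines the cellular characters of $G(r,p,n)$. In the remaining cases we do not know how $m_\bb(\lambda)$ is divided among the constituents.

\end{document}
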